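# A short proof of the integral formula for tempered Gross–Prasad multiplicities

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, with $p$ arbitrary, and let $\psi$ be a nontrivial character of $F$. Consider a nondegenerate quadratic space $(V,q)$ with an orthogonal decomposition $V=W\oplus Fv_0\oplus Z$, where $Z$ has a hyperbolic basis $v_{\pm1},\dots,v_{\pm r}$. Put $G=SO(V)$ and $H=SO(W)$. Let $U$ be the unipotent radical of the stabilizer of the flag generated by $v_r,\dots,v_1$, and put $\xi(u)=\psi(\sum_{i=0}^{r-1}q(uv_i,v_{-i-1}))$. For irreducible representations $\pi$ of $G$ and $\rho$ of $H$, set $m(\rho,\pi)=\dim \mathrm{Hom}_{HU}(\pi,\rho\otimes\xi)$. In [W1], Waldspurger attached to the two characters the number
$$m_{geom}(\rho,\pi)=\sum_{T\in\mathcal T}|W(H,T)|^{-1}\int_Tc_{\check\rho}(t)c_\pi(t)D^H(t)\Delta(t)^r\,dt,$$
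whose ingredients are recalled in 3.4. We give a new proof of the main theorem of [W2].

**Theorem.** *If $\pi$ and $\rho$ are irreducible and tempered, then $m(\rho,\pi)=m_{geom}(\rho,\pi)$.*

The proof in [W1] and [W2] compares two expansions of a local trace formula, as do the later treatments of Beuzart-Plessis [B2] and Luo [L]. That method needs the Plancherel formula, weighted characters, weighted orbital integrals and many estimates. None of these appears below. We introduce homology groups $\mathcal E_i(\pi,\rho)$ with $\dim\mathcal E_0(\pi,\check\rho)=m(\rho,\pi)$, and prove two statements:

(A) $\mathcal E_i(\pi,\rho)=0$ for $i>0$ when $\pi$ and $\rho$ are tempered;

(B) the Euler characteristic $EP(\pi,\check\rho)$ equals $m_{geom}(\rho,\pi)$ for all $\pi,\rho$ of finite length.

The idea for (B) is as follows. A resolution on a convex part of the building shows that $EP$ is *local*: it vanishes when the two characters have disjoint supports. Near any point, a character is a combination of induced characters and of supercuspidal characters of a very simple kind. The induced ones are handled by induction on the dimension, and the others by descent and a change of scale.

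Statements (A) and (B) were conjectured by Prasad [P1] as an explanation of the theorem. Chen [C] proved (A) using the local Langlands correspondence, and (B) was then deduced *from* Waldspurger's theorem ([P2], [C]). Here the implication is reversed, and (A) is obtained from Aubert's complex, without Langlands parameters. Several ideas are borrowed:

- The filtration of 3.2 is that of [GGP] §15 and [MW2]. It was used homologically in [P1] and [C].
- Section 5 is modelled on the proof of Kazhdan's orthogonality conjecture in [SS].
- At the identity, the cusp forms of 2.2 are those of [B1].
- Descent followed by homogeneity is the pattern of the geometric side of [B2].

We use nothing from [W2]. For the proof of the theorem, we take from [W1] only the definition and convergence of $m_{geom}$ and general facts on quasi-characters. Its supercuspidal case is proved again here.

Section 1 collects standard results. Section 2 describes quasi-characters locally. Section 3 shows that both sides of (B) behave in the same way under parabolic induction. Section 4 proves (A), section 5 proves locality, and section 6 proves (B) and the theorem.

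## 1. Notation and recollections

### 1.1. General notation

Algebraic groups are identified with their groups of $F$-points. Representations are smooth and complex. Those denoted $\pi,\rho,\tau,\sigma$ have finite length, and virtual representations have complex coefficients. The functors $i_P$ and $r_P$ are normalized. We write $\sigma\le\pi$ when $\sigma$ is an irreducible subquotient of $\pi$. For a connected reductive group $G$, we denote by $A_G$ its maximal split central torus, by $G_x$ the connected centralizer of $x$, and by $D^G$ the absolute value of the Weyl discriminant.

We put $q(v)=q(v,v)/2$ and write $\mathbb H$ for the hyperbolic plane. If $V=S\oplus V_0\oplus S^*$ with $S,S^*$ isotropic and in duality, the stabilizer $P_S$ of $S$ in $SO(V)$ has Levi component $GL(S)\times SO(V_0)$. The corresponding functors are written $\tau\rtimes\pi_0$ and $r_S$.

For $\tau$ irreducible on $GL_k$, $k\geq 1$, the *exponent* $e(\tau)$ is the real number such that $|\det|^{-e(\tau)}\tau$ has unitary central character. By Casselman's criterion, $e(\tau)\ge0$ whenever $\tau\otimes\pi_0\le r_S\pi$ with $\pi$ tempered.

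We denote by $\tau^{(i)}$ the Bernstein–Zelevinsky derivatives [BZ], and put $w(\tau)=\dim\tau^{(k)}$. The following condition on $\tau$ will recur:

$(*)$ $\quad e(\sigma)>-1/2$ for all $\sigma\le\tau^{(i)}$ and $0\le i<k$.

By the Leibniz rule, it is stable under the product $\times$.

### 1.2. Aubert's complex

From here to the end of section 2, $G$ is any connected reductive group. Let $\mathcal A(\pi)$ be the complex whose term of degree $m$ is $\bigoplus i_Pr_P\pi$, the sum being over the standard parabolic subgroups of corank $m$. It is an exact functor of $\pi$.

Suppose $\pi$ irreducible, with cuspidal support on a Levi subgroup $M$, and put $a=\dim A_M-\dim A_G$. Then $\mathcal A(\pi)$ has cohomology only in degree $a$. This cohomology is an irreducible representation $\pi^*$ with the same cuspidal support [Au]. If $A_G=1$, irreducible representations with this support have projective dimension $a$ ([SS] III.3).

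For linear groups, $*$ is Zelevinsky's involution ([Z], [Au]). It preserves exponents and commutes with $\times$ in the Grothendieck group. Moreover:

(1) if $\tau\otimes\tau'\le r_{(k,j)}\sigma$, then $\tau'^*\otimes\tau^*\le r_{(j,k)}\sigma^*$;

(2) if $\delta$ is essentially square integrable, $\delta^*$ has just one nonzero derivative of positive order, and this is either a representation of $GL_0$ or irreducible of exponent $e(\delta)-1/2$.

### 1.3. Quasi-characters

For this paragraph see [HC2] and [W1] §§2–4. A *$G$-domain* is an open and closed subset that is invariant under conjugation. The union $G_c$ of the compact subgroups is one. The set $\Gamma(G)$ of semisimple classes in $G_c$, with the topology defined by the $G$-domains, is a profinite space. Supports of invariant functions on $G_c$ are taken in $\Gamma(G)$.

Let $x\in G_c$ be semisimple. It has a basis of neighbourhoods $\Omega=\{g^{-1}xe^Xg;\ X\in\omega,\ g\in G\}$, where $\omega$ is a *good neighbourhood* of $0$ in $\mathfrak g_x$. Such an $\omega$ is open, closed and $Z_G(x)$-invariant. We identify it with $e^\omega\subset G_x$, compatibly with measures. We have $D^G(xe^X)=D^G(x)D^{G_x}(X)$ for semisimple $X\in\omega$, and:

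(1) if $X\in\omega$ and $g^{-1}xe^Xg\in xe^\omega$, then $g\in Z_G(x)$;

$$(2)\qquad\int_\Omega u(y)\,dy=D^G(x)[Z_G(x):G_x]^{-1}\int_{G_x\backslash G}\int_\omega u^g(X)\,dX\,dg,$$
where $u^g(X)=\mathbf 1_\omega(X)u(g^{-1}xe^Xg)$. For an invariant function $\theta$, we write $\theta_x$ instead of $\theta^g$.

Fourier transforms are defined by $\psi$ and a nondegenerate invariant symmetric form $\langle\,,\rangle$. For a nilpotent orbit $\mathcal O$, let $\hat\jmath(\mathcal O,\cdot)$ be the Fourier transform of its canonical measure. The germs at $0$ of these functions are linearly independent, and we call their linear combinations simply *germs*. We have
$$(3)\qquad\hat\jmath(\mathcal O,X/\lambda)=|\lambda|^{\dim\mathcal O/2}\,\hat\jmath(\mathcal O,X)\qquad(\lambda\in F^{\times2}).$$
Let $\mathcal Q(G)$ be the space of quasi-characters on $G_c$. These are the invariant functions $\theta$ such that, for every $x$, one has $\theta_x=\sum_{\mathcal O}c_{\theta,\mathcal O}(x)\hat\jmath(\mathcal O,\cdot)$ near $0$ in $\mathfrak g_x$. Every $Z_G(x)$-invariant germ comes from an element of $\mathcal Q(G)$ supported arbitrarily near $x$. We denote by $\theta_\pi$ the character of $\pi$ *restricted to $G_c$*. It belongs to $\mathcal Q(G)$.

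For $Y\in\mathfrak g$ regular semisimple, the Fourier transform of the orbital integral at $Y$ agrees near $0$, locally uniformly in $Y$, with a germ $\gamma^G(Y)$. Its coefficients are the Shalika germs, which are locally constant and linearly independent. Hence:

(4) $\gamma^G$ is locally constant, and its values on any dense set span the space of germs.

Up to a positive factor, $\gamma^G(Y/\lambda)$ is the dilate $X\mapsto\gamma^G(Y)(X/\lambda)$.

Finally, let $\mathcal O$ be the orbit of a regular nilpotent element $N$. Then ([R], [MW1], and [V] for $p=2$):

(5) $c_{\theta_\pi,\mathcal O}(1)$ is the dimension of the space of Whittaker functionals on $\pi$ for the generic character defined by $N$.

### 1.4. Induction of invariant functions

For a Levi subgroup $M$ and an invariant function $\vartheta$ on $M$, define, for $y$ strongly regular,
$$D^G(y)^{1/2}\,\mathrm{Ind}_M^G\vartheta(y)=\sum_{g\in M\backslash G,\ gyg^{-1}\in M}D^M(gyg^{-1})^{1/2}\vartheta(gyg^{-1}).$$
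This computes the characters of induced representations [vD]. The same definition applies to Lie algebras. For $Y\in\mathfrak m$, the germ $\mathrm{Ind}_M^G\gamma^M(Y)$ is a positive multiple of $\gamma^G(Y)$.

Take $y=xe^X$. The condition $gyg^{-1}\in M$ means that $g^{-1}A_Mg$ commutes with $y$. By 1.3(1), this happens exactly when it commutes with $x$ and $X$. Grouping the $g$ into double cosets gives, near $0$,
$$(1)\qquad D^G(x)^{1/2}(\mathrm{Ind}_M^G\vartheta)_x=\sum_gD^M(gxg^{-1})^{1/2}\,\mathrm{Ind}_{g^{-1}Mg\cap G_x}^{G_x}\big(\vartheta_{gxg^{-1}}\circ\mathrm{Ad}\,g\big),$$
where $g$ runs over the finite set $M\backslash\{g;\ gxg^{-1}\in M\}/G_x$.

## 2. Cusp forms and quasi-characters

### 2.1. The distribution attached to a cusp form

A *cusp form* is a function $f\in C_c^\infty(G)$ such that $\int_{U_P}f(gu)\,du=0$ for all $g$ and all proper parabolic subgroups $P$, where $U_P$ is the unipotent radical. For $u\in C_c^\infty(G)$, put
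$$\theta_f(u)=\int_{A_G\backslash G}\int_Gf(g^{-1}yg)u(y)\,dy\,dg.$$
The outer integrand has compact support [HC1]. As with characters, we restrict $\theta_f$ to $G_c$. If $A_G=1$, the cusp forms are the finite sums of coefficients of supercuspidal representations, and the Schur relations give
$$(1)\qquad\theta_f=\sum_{\pi\text{ supercuspidal}}\mathrm{tr}\,\check\pi(f)\,\theta_\pi.$$

**Lemma.** *For every cusp form $f$ and every $G$-domain $\Omega\subset G_c$, there is a virtual representation $\pi$ such that $\mathbf 1_\Omega\theta_f=\theta_\pi$.*

Proof. The distribution $\theta=\mathbf 1_\Omega\theta_f$ on $G$ is given by the integral above, with $f'=\mathbf 1_\Omega f$ in place of $f$. The inner integral is the value at $1$ of the convolution of $u$ with a conjugate of $y\mapsto f'(y^{-1})$. Hence $\theta(u)=\theta(\varepsilon u)$, where $\varepsilon$ is the central idempotent of a suitable finite set of Bernstein components.

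Let $E$ be the span of the $\theta_\pi$ for $\pi$ in these components. Their Grothendieck group is spanned by finitely many families $i_P(\sigma\otimes\chi)$, with $\chi$ unramified ([BDK] 3.1). Since $\chi$ is trivial on compact elements, $E$ is finite-dimensional.

Suppose that $u\in C_c^\infty(G_c)$ is annihilated by $E$. Then $\varepsilon u$ is annihilated by all irreducible characters, so $\theta(u)=\theta(\varepsilon u)=0$ by Kazhdan's density theorem [K]. Thus $\theta\in E$. $\square$

### 2.2. Cusp forms concentrated near a semisimple point

Let $x,\omega,\Omega$ be as in 1.3. Let $Y\in\mathfrak g_x$ be regular and elliptic in $\mathfrak g$. This forces $A_{G_x}=A_G$.

**Lemma.** *For every sufficiently small $t\in F^{\times2}$, there is a cusp form $f=f_t$, supported in $\Omega$, such that:*

*(i) each $f^g$ is a cusp form on $G_x$, and $(\theta_f)_x=\int_{G_x\backslash G}\theta_{f^g}\,dg$;*

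*(ii) the germ of $(\theta_f)_x$ is a positive multiple of $\sum_{z\in Z_G(x)/G_x}\gamma^{G_x}(zYz^{-1}/t)$;*

*(iii) if $x=1$, the function $X\mapsto f_t(e^{tX})$ does not depend on $t$.*

Proof. Write $\mathfrak g=\mathfrak g_x\oplus\mathfrak q$, where $\mathfrak q=(1-\mathrm{Ad}\,x)\mathfrak g$ is orthogonal to $\mathfrak g_x$. Choose a lattice $L=L_x\oplus L_{\mathfrak q}$ so large that $Y+L^\perp$ consists of regular elliptic elements. Here $L^\perp$ is the dual lattice for $\psi(\langle\,,\rangle)$.

For small $t$, the Campbell–Hausdorff formula shows that $K=\exp(tL)$ is a group and that $\chi(e^X)=\psi(\langle Y,X\rangle/t)$ is a character of $K$. Put $f(xk)=\chi(k)$ for $k\in K$, and $f=0$ outside $xK$. Then (iii) is clear.

Let $P$ be a proper parabolic subgroup. If $\chi$ were trivial on $K\cap U_P$, we would have $Y\in(L\cap\mathfrak u_P)^\perp=L^\perp+\mathfrak p$. This is impossible, since $\mathfrak p$ contains no regular elliptic element. As $f(gk)=f(g)\chi(k)$, it follows that $f$ is a cusp form. In the same way,
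$$\varphi(X)=\mathbf 1_{tL_x}(X)\,\psi(\langle Y,X\rangle/t)$$
is a cusp form on $G_x$.

Consider the analytic map $(X,Q)\mapsto\log(x^{-1}e^{-Q}xe^Xe^Q)$ near $0$ in $\mathfrak g_x\times\mathfrak q$. Its linear part $X+(1-\mathrm{Ad}\,x^{-1})Q$ is invertible. For small $t$, it therefore sends $tL_x\times tL'$ bijectively onto $tL$, where $L'=(1-\mathrm{Ad}\,x^{-1})^{-1}L_{\mathfrak q}\subset\mathfrak q$. The nonlinear terms are $O(t^2)$, and $\langle Y,\mathfrak q\rangle=0$. So on this set
$$f(e^{-Q}xe^Xe^Q)=\varphi(X).$$
By 1.3(1), $f^g=0$ unless $g=ze^Q$ with $z\in Z_G(x)$ and $Q\in tL'$. This expression of $g$ is unique, by the bijectivity above at $X=0$. For such $g$ we get $f^g(X)=\varphi(z^{-1}Xz)$. This is the first part of (i).

The second part follows by applying 1.3(2) to the inner integral defining $\theta_f(u)$ and exchanging the integrations. The exchange is legitimate because, for $u'\in C_c^\infty(\omega)$, the function $g\mapsto\int_\omega f^gu'$ has compact support modulo $A_G$.

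Finally, $\varphi(X)$ is the mean of $\psi(\langle Y',X\rangle/t)$ over $Y'\in Y+L_x^\perp$. So $\theta_\varphi$ is a mean, with positive weights, of the Fourier transforms of the orbital integrals at the points $Y'/t$. If $L$ is large enough, $\gamma^{G_x}$ is constant on $Y+L_x^\perp$. Then (ii) follows from (i). $\square$

### 2.3. Local generation of quasi-characters

**Proposition.** *(i) Let $\theta\in\mathcal Q(G)$ and $x\in\Gamma(G)$. Near $x$, the function $\theta$ is a linear combination of functions $\theta_f$, with $f$ as in lemma 2.2, and of functions $\mathrm{Ind}_M^G\vartheta$, with $M\ne G$ and $\vartheta\in\mathcal Q(M)$.*

*(ii) Every element of $\mathcal Q(G)$ is $\theta_\pi$ for some virtual representation $\pi$.*

Proof. By 1.3(4), we can choose finitely many $Y\in\mathfrak g_x$, regular in $\mathfrak g$, such that the $\gamma^{G_x}(Y)$ span the germs on $\mathfrak g_x$. The $\gamma^{G_x}(Y/t)$ then span them too, for any $t\in F^{\times2}$. We take $t$ small. The germ of $\theta_x$ is $Z_G(x)$-invariant, so it is a combination of the sums
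$$\sum_{z\in Z_G(x)/G_x}\gamma^{G_x}(zYz^{-1}/t).$$
If $Y$ is elliptic in $\mathfrak g$, lemma 2.2 realizes this sum. If not, the centralizer of $Y$, which contains $x$, lies in a proper Levi subgroup $M$. Take $\vartheta\in\mathcal Q(M)$, supported very near $x$, with germ $\sum_{z\in Z_M(x)/M_x}\gamma^{M_x}(zYz^{-1}/t)$. Only the $g\in MZ_G(x)$ contribute to 1.4(1). That formula shows that the germ of $(\mathrm{Ind}_M^G\vartheta)_x$ is a positive multiple of the required sum. This proves (i).

By (i) and a partition of $\Gamma(G)$, any $\theta$ is a finite sum of terms $\mathbf 1_\Omega\theta_f$ and $\mathbf 1_\Omega\mathrm{Ind}_M^G\vartheta=\mathrm{Ind}_M^G(\mathbf 1_{\Omega\cap M}\vartheta)$. So (ii) follows from lemma 2.1 and induction on $\dim G$. $\square$

We record a consequence. Let $P=MU_P$, and let $N\in\mathfrak p$ be regular nilpotent, with projection $N_M\in\mathfrak m$. Then:

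(1) for every germ $\gamma$ on $\mathfrak m$, the coefficient of the orbit of $N$ in $\mathrm{Ind}_M^G\gamma$ equals that of the orbit of $N_M$ in $\gamma$.

Indeed, by (ii) we may take for $\gamma$ the germ of a character. By 1.3(5), the assertion is then Rodier's heredity of Whittaker functionals ([CS] §1).

## 3. The two bilinear forms and parabolic induction

### 3.1. Homology

Two quadratic spaces $V,W$ are *compatible* if their difference in the Witt group is the class of a line. If $\dim V>\dim W$, we are then in the situation of the introduction, uniquely up to conjugation by $G$. We put
$$\mathcal E_i(\pi,\rho)=\mathcal E_i(\rho,\pi)=H_i(H,\pi_{U,\xi}\otimes\rho),$$
where $\pi_{U,\xi}$ is the twisted Jacquet module and $H_i$ is smooth homology. These groups have long exact sequences in each variable. They vanish when $i$ exceeds the projective dimension of $\rho$, which is at most the rank of $H$. The dual of $\mathcal E_0(\pi,\check\rho)$ is $\mathrm{Hom}_{HU}(\pi,\rho\otimes\xi)$. We have:

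(1) if $r=0$, each Bernstein component of $\pi|_H$ is finitely generated.

This follows from the first theorem of [AAG]. Let $\mathbf H$ be an algebraic subgroup of a reductive group $\mathbf G$, with finitely many orbits on each flag variety, and suppose that $\mathrm{Hom}_{\mathbf H}(\Pi,\mathbb C)$ is finite-dimensional for all irreducible $\Pi$. That theorem says that $C_c^\infty(\mathbf G/\mathbf H)^{\mathbf K}$ is finitely generated over the Hecke algebra of any compact open subgroup $\mathbf K$.

By [AGRS], it applies to the spherical pair $(G\times H,H)$. Let $K\subset G$ and $K'\subset H$ be compact open, with $\pi$ generated by $\pi^K$. If $u_1,\dots,u_n$ generate the bimodule $C_c^\infty(K'\backslash G/K)$, then the finite-dimensional spaces $\pi(u_j)\pi^K$ generate $\pi^{K'}$ over the Hecke algebra of $H$. This gives (1).

Since the Bernstein components are noetherian, the $\mathcal E_i$ are finite-dimensional when $r=0$.

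### 3.2. Restriction of an induced representation

Suppose $d=\dim V=\dim W+1$ and $V=S\oplus V_0\oplus S^*$, with $k=\dim S\ge1$. Define $W_j$ by $W\simeq\mathbb H^j\oplus W_j$, when this is possible.

**Lemma.** *The restriction of $\tau\rtimes\pi_0$ to $H$ has a finite filtration with quotients*
$$|\det|^{1/2}\tau^{(k-j)}\rtimes R_j,\qquad0\le j\le k.$$
*Each $j<k$ occurs once, and $j=k$ occurs at most twice. Here $R_j$ is a smooth representation of $SO(W_j)$ such that $H_*(SO(W_j),R_j\otimes\rho')=\mathcal E_*(\pi_0,\rho')$ for all $\rho'$.*

Proof. The modulus of $P_S$ is $|\det|^{d-k-1}$. That of the stabilizer in $H$ of an isotropic space of dimension $j$ is $|\det|^{d-j-2}$. By Witt's theorem, the $G$-translates of $S$ contained in $W$ form at most two closed $H$-orbits. These give the quotients with $j=k$, where $R_k$ is the restriction of $\pi_0$.

The other translates form one open orbit. We may assume that $S$ belongs to it and that $v_0=q(v_0)s_k+s_k^*$, for dual bases $(s_i)$ and $(s_i^*)$ of $S$ and $S^*$. Put $S'=S\cap W=\langle s_1,\dots,s_{k-1}\rangle$ and $w_0=q(v_0)s_k-s_k^*\in W$. An element $h\in H$ stabilizes $S$ exactly when $hS'=S'$ and $hw_0\in w_0+S'$. Thus
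$$H\cap P_S=(GL(S')\times SO(V_0))\,U',$$
where $U'$ is the unipotent radical of the stabilizer of $S'$ in $H$. This group acts on $S$ through the full mirabolic subgroup.

By [BZ] 3.5, the restriction of $\tau$ to the mirabolic subgroup has a filtration indexed by $0\le j<k$. Its quotients are the unnormalized compact inductions from $GL_jN_j$ of $|\det|^{(k-j)/2}\tau^{(k-j)}\otimes\psi_j$. Here $N_j$ is the unipotent radical of type $(j,1,\dots,1)$, and $\psi_j(n)=\psi(\sum_{i>j}n_{i,i+1})$.

The inverse image of $GL_jN_j$ in $H\cap P_S$ is the product of two groups. One is the unipotent radical of the stabilizer of $\langle s_1,\dots,s_j\rangle$ in $H$, on which $\psi_j$ is trivial. The other is $GL_j\times SO(V_0)U_j$, where $(U_j,\psi_j)$ is the analogue of $(U,\xi)$ for the pair $(W_j,V_0)$.

Induction in stages gives the stated quotient, with $R_j=\mathrm{ind}_{SO(V_0)U_j}^{SO(W_j)}(\pi_0\otimes\psi_j)$. The twist is $1/2$ because $(k-j)+(d-k-1)-(d-j-2)=1$. The last assertion is Shapiro's lemma. $\square$

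### 3.3. Induction and homology

**Proposition.** *The groups $\mathcal E_i$ are always finite-dimensional, so that $EP=\sum(-1)^i\dim\mathcal E_i$ is defined and bilinear. Let $V=S\oplus V_0\oplus S^*$ be compatible with $W$, with $\dim V\le\dim W+1$. Then:*

*(i) $EP(\tau\rtimes\pi_0,\rho)=w(\tau)EP(\pi_0,\rho)$;*

*(ii) if $\rho$ is tempered and $\tau$ satisfies $(*)$, then $\mathcal E_i(\tau\rtimes\pi_0,\rho)\simeq\mathcal E_i(\pi_0,\rho)^{\oplus w(\tau)}$ for all $i$.*

Proof. Suppose first that $\dim V=\dim W+1$. The quotient $j=0$ of lemma 3.2 contributes $\mathcal E_*(\pi_0,\rho)^{\oplus w(\tau)}$. By Frobenius reciprocity and the Künneth formula, the contribution of a quotient with $j\ge1$ is built, through long exact sequences, from the groups
$$H_*(GL_j,|\det|^{1/2}\sigma\otimes\sigma')\otimes\mathcal E_*(\pi_0,\rho').$$
Here $\sigma\le\tau^{(k-j)}$, and $\sigma'\otimes\rho'$ is a constituent of a Jacquet module of $\rho$.

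The action of the centre shows that the first factor vanishes unless $\frac12+e(\sigma)+e(\sigma')=0$. This proves (ii).

For arbitrary $\rho$, take for $\tau$ a principal series twisted by a large power of $|\det|$. The same vanishing gives $\mathcal E_*(\pi_0,\rho)=\mathcal E_*(\tau\rtimes\pi_0,\rho)$, which is finite-dimensional by 3.1. Every compatible pair occurs as such a pair $(W,V_0)$, so the first assertion follows.

The first factor is finite-dimensional, and its Euler characteristic is unchanged by unramified twists of $\sigma$. A general twist kills it, so this Euler characteristic is zero. This proves (i).

In general, let $\dim V+2l=\dim W+1$ and let $\iota$ be the representation $1\times\dots\times1$ of $GL_l$. It satisfies $(*)$, and $w(\iota)=1$. Apply the first case to both sides of $\iota\rtimes(\tau\rtimes\pi_0)=(\iota\times\tau)\rtimes\pi_0$. $\square$

### 3.4. The geometric form

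Let $V,W$ be compatible, with $\dim V>\dim W$. One of them has even dimension and the other odd dimension. Define $\nu\in F^\times/F^{\times2}$ by requiring that the even space minus the odd space be $\langle\nu\rangle$ in the Witt group.

Consider the orthogonal decompositions $W=E\oplus W''$, $V=E\oplus V''$ such that $\dim E$ is even and the odd one of $V'',W''$ is split. The group of the other one is then quasi-split. The set $\mathcal T$ represents the $H$-classes of anisotropic maximal tori $T$ of the groups $SO(E)$, the case $E=0$ included. Each $T$ has mass $1$, and $W(H,T)=\mathrm{Norm}_H(T)/Z_H(T)$. Put $\Delta(t)=|\det(1-t)_{|E}|$.

For $t\in T$ in general position, $Z_G(t)=T\times SO(V'')$ and $Z_H(t)=T\times SO(W'')$. For a quasi-character $\theta$ on either group, $c_\theta(t)$ is the coefficient $c_{\theta,\mathcal O}(t)$ of a regular orbit $\mathcal O$. This orbit is unique except for an even space of dimension at least $4$. In that case one takes the orbit $\mathcal O_\nu$ of the regular nilpotent elements of $\mathfrak{so}(V_1)$, where $V_1$ is a hyperplane of the form $\langle\nu\rangle\oplus\mathbb H^m$.

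For $\theta\in\mathcal Q(G)$ and $\theta'\in\mathcal Q(H)$, put
$$I(\theta,\theta')=I(\theta',\theta)=\sum_{T\in\mathcal T}|W(H,T)|^{-1}\int_Tc_\theta(t)c_{\theta'}(t)D^H(t)\Delta(t)^r\,dt.$$
This converges absolutely ([W1] §7), and $m_{geom}(\rho,\pi)=I(\theta_\pi,\theta_{\check\rho})$. It is an integral over the $H$-conjugacy classes of the elements $t$, for a measure which is locally that of $T$.

### 3.5. Induction and the geometric form

**Lemma.** *Let $V=S\oplus V_0\oplus S^*$ be compatible with $W$, the dimensions being arbitrary. Then $I(\theta_{\tau\rtimes\pi_0},\theta')=w(\tau)I(\theta_{\pi_0},\theta')$.*

Proof. We first write $I$ symmetrically. Let $\mathcal C$ be the set of isomorphism classes of pairs $(E,t)$ such that:

- $E$ is an even quadratic space, and the odd space of our pair minus $E$ is the Witt class of a line;
- $t\in SO(E)$ has distinct eigenvalues, and its centralizer $T$ is anisotropic.

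Give $\mathcal C$ the measure which is locally that of $T$. Like $\nu$, it depends only on the Witt classes of $V$ and $W$.

An isometric embedding $\iota:E\to V$ defines an element $t_\iota\in SO(V)$, trivial on $(\iota E)^\perp$. Since $\mathrm{Aut}(E,t)=T$, the $SO(V)$-orbits of embeddings correspond bijectively to the conjugacy classes of these elements. Summing over these orbits, put
$$b_\theta(E,t)=\sum_\iota D^{SO(V)}(t_\iota)^{1/2}c_\theta(t_\iota),$$
and define $b_{\theta'}$ in the same way with $W$. If $E$ embeds in the smaller space, its embeddings in the larger one form a single orbit. In the notation of 3.4, we have $D^G(t)=D^H(t)\Delta(t)^{2r+1}$. Therefore, whichever space is larger,
$$I(\theta,\theta')=\int_{\mathcal C}b_\theta\,b_{\theta'}\,\Delta^{-1/2}.$$

It remains to see that $b_{\theta_{\tau\rtimes\pi_0}}=w(\tau)b_{\theta_{\pi_0}}$. Apply 1.4(1) with $M=GL(S)\times SO(V_0)$. The centralizers of the $t_\iota$ are connected, so we obtain a sum over the $M$-classes of those $t_\iota$ which lie in $M$.

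For such an element, the centre of $GL(S)$ acts on $\iota E$ through the anisotropic torus $T$, hence trivially. So $\iota E\subset V_0$, and the sum is over the $SO(V_0)$-orbits of embeddings of $E$ in $V_0$.

Write $V''=S\oplus V_0''\oplus S^*$. The prescribed regular orbit for $V''$ contains an element which stabilizes $S$ and induces the prescribed orbit on $V''_0$. Indeed, when there is a choice of orbit, take a hyperplane $V_1$ containing $S\oplus S^*$. By 2.3(1) and 1.3(5), the term indexed by $\iota$ is then $w(\tau)D^{SO(V_0)}(t_\iota)^{1/2}c_{\theta_{\pi_0}}(t_\iota)$. $\square$

## 4. Vanishing of the higher homology

### 4.1. Exponents

Call a representation $\rho$ of $SO(W)$ *positive*, resp. *almost tempered*, if $e(\tau)>0$, resp. $e(\tau)>-1/2$, for every nonzero isotropic $S$ and every $\tau\otimes\rho_0\le r_S\rho$. Both conditions depend only on the constituents of $\rho$. Tempered representations are almost tempered.

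**Lemma.** *Let $\rho$ be positive and $\tau\otimes\rho_0\le r_S\rho$. Then $\tau^*$ satisfies $(*)$. If $w(\tau^*)\ne0$, then $\rho_0$ is almost tempered.*

Proof. By the Langlands classification, $\tau$ embeds in a product $\delta_1\times\dots\times\delta_s$ of essentially square integrable representations with $e(\delta_1)\le\dots\le e(\delta_s)$. By Frobenius reciprocity, $\delta_1$ is the linear factor of a constituent of a Jacquet module of $\rho$. So all $e(\delta_i)$ are positive. By 1.2(2), each $\delta_i^*$ satisfies $(*)$. Hence so does $\tau^*\le\delta_1^*\times\dots\times\delta_s^*$.

Now let $\tau'\otimes\rho_1\le r_{S'}\rho_0$. By transitivity, $\tau\otimes\tau'$ occurs in a Jacquet module of some $\sigma$ with $\sigma\otimes\rho_1\le r_{S\oplus S'}\rho$. If $w(\tau^*)\neq0$, then 1.2(1) gives $\tau'^*\le(\sigma^*)^{(\dim S)}$. The first assertion, applied to $\sigma$, gives $e(\tau')=e(\tau'^*)>-1/2$. $\square$

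### 4.2. The vanishing theorem

**Theorem.** *Let $V,W$ be compatible, with $\dim W<\dim V$. If $\pi$ is tempered and $\rho$ is almost tempered, then $\mathcal E_i(\pi,\rho)=0$ for all $i>0$.*

Proof. Fix $V$ and $\pi$, and write $\mathcal E_i(\rho)=\mathcal E_i(\pi,\rho)$. Call $\rho$ *acyclic* if these groups vanish for $i>0$. We argue by induction on $\dim W$. We first prove:

(1) an irreducible positive $\rho$ is acyclic.

Positivity excludes $W=\mathbb H$, whose two isotropic lines give opposite exponents. So $A_H=1$. Let $\mathcal S$ be the set of nonzero isotropic subspaces stable under a fixed minimal parabolic subgroup. Form the complex $C$ whose term of degree $m$ is $\bigoplus i_Pr_P\rho$, the sum being over the chains of $m$ elements of $\mathcal S$, with $P$ the stabilizer of the chain.

This is $\mathcal A(\rho)$, unless $W=\mathbb H^n$ with $n\ge2$. In that case $C$ comes from a subdivision of the simplex indexing $\mathcal A(\rho)$: one adds the midpoint of the edge joining the two Lagrangians, which corresponds to their intersection. Subdivision does not change cohomology.

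Thus $C$ is quasi-isomorphic to $\rho^*[-a]$, where $a$ is the projective dimension of $\rho^*$. In hyperhomology we get $\mathcal E_i(C)=\mathcal E_{i+a}(\rho^*)=0$ for $i>0$. Since $C^0=\rho$, there is an exact sequence
$$\mathcal E_i(C)\to\mathcal E_i(\rho)\to\mathcal E_{i-1}(C^{\ge1}).$$

Filter $C^{\ge1}$ according to the largest member $S$ of the chain. The quotient attached to $S$ is obtained by applying Aubert's complex for $GL(S)$ to $r_S\rho$, inducing to $H$, and shifting by one. So $C^{\ge1}$ is a successive extension of complexes quasi-isomorphic to
$$(\tau^*\rtimes\rho_0)[-1-b],\qquad\tau\otimes\rho_0\le r_S\rho,\quad b\ge0.$$
For such a complex, $\mathcal E_{i-1}$ equals $\mathcal E_{i+b}(\tau^*\rtimes\rho_0)$. By lemma 4.1 and proposition 3.3(ii), applied with $\pi$ as the tempered representation, this is $\mathcal E_{i+b}(\rho_0)^{\oplus w(\tau^*)}$. It vanishes for $i>0$, by lemma 4.1 and the induction hypothesis. This proves (1).

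Next we prove:

(2) an irreducible almost tempered $\rho$ which is not positive embeds in an acyclic almost tempered representation.

Choose $S$ and $\tau\otimes\rho_0\le r_S\rho$ with $e=e(\tau)$ minimal, so that $-1/2<e\le0$. After decomposing $r_S\rho$ under the centre of $GL(S)$, we may take $\tau\otimes\rho_0$ to be a quotient. Then $\rho\subset\tau\rtimes\rho_0$. Minimality and the transitivity of Jacquet functors give two facts.

- In a constituent of a Jacquet module of $\tau$, the first factor has exponent $\ge e$. Consequently the last factor has exponent $\le e$.
- If $\tau'\otimes\rho_1\le r_{S'}\rho_0$, a weighted mean of $e$ and $e(\tau')$ is $\ge e$. So $e(\tau')\ge e$.

In particular $\tau$ satisfies $(*)$ and $\rho_0$ is almost tempered. By 3.3(ii) and induction, $\tau\rtimes\rho_0$ is acyclic.

By the geometric lemma [BZ], the linear factor of a constituent of a Jacquet module of $\tau\rtimes\rho_0$ is a subquotient of some $\tau_1\times\tau'\times\check\tau_3$, where some factors may be absent. Here $\tau_1\otimes\tau_2\otimes\tau_3$ occurs in a Jacquet module of $\tau$, and $\tau'$ is as above. Each factor has exponent $\ge e$, since $-e\ge e$. So $\tau\rtimes\rho_0$ is almost tempered, which proves (2).

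We finish by descending induction on $i$, the assertion being true for large $i$. Let $i\ge1$, and suppose that $\mathcal E_{i+1}$ vanishes on almost tempered representations of $H$. For an embedding $\rho\subset\rho'$ as in (2), the exact sequence $\mathcal E_{i+1}(\rho'/\rho)\to\mathcal E_i(\rho)\to\mathcal E_i(\rho')$ gives $\mathcal E_i(\rho)=0$. Together with (1), this covers all irreducible almost tempered representations, hence all those of finite length. $\square$

## 5. Locality of the Euler characteristic

In this section $V=W\oplus Fv_0$.

### 5.1. A convex subcomplex of the building

**Lemma.** *If $\dim V$ is odd, the building of $G$ has a nonempty $H$-stable convex subcomplex $\Sigma$ with finitely many $H$-orbits of facets.*

Proof. By [BT] §2, which includes the case $p=2$, the building is a $G$-stable set of additive norms on $V$. An apartment corresponds to a maximal hyperbolic system $(e_{\pm i})$, with anisotropic complement $V_{an}$. It consists of the norms
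$$\alpha\Big(v+\sum a_ie_i\Big)=\min\Big(\tfrac12\mathrm{val}\,q(v),\ \min_i(\mathrm{val}(a_i)+x_i)\Big)\qquad(v\in V_{an}),$$
where the $x_i$ are real and $x_{-i}=-x_i$.

Since $\dim V$ is odd, $V_{an}\ne0$. Put $\Lambda=\frac12\mathrm{val}\,q(V_{an}\smallsetminus\{0\})$. This set does not depend on the apartment, and it is stable under translation by $\mathbb Z$ and under change of sign. The hyperplanes $x_i=c$ with $c\in\Lambda$ are walls. Indeed, they bound the fixed sets of the root elements which send $e_{-i}$ to $e_{-i}+v-q(v)e_i$.

Choose $c\in\Lambda$ such that $\Sigma=\{\alpha;\ \alpha(v_0)\ge c\}$ is nonempty. This set is $H$-stable. Its trace on an apartment is either empty or defined by inequalities $x_i\ge c-\mathrm{val}(a_i)$, so it is an intersection of half-apartments. Hence $\Sigma$ is a convex subcomplex.

For fixed $\alpha$, the condition $g\alpha\in\Sigma$ says that $g^{-1}v_0$ lies in a fixed lattice. This defines a compact subset of the quadric $H\backslash G$. Stabilizers of facets are open and $G$ has finitely many orbits of facets, so the finiteness follows. $\square$

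### 5.2. Characters with disjoint supports

**Proposition.** *Let $\pi,\rho$ be virtual representations of $G,H$. If the image in $\Gamma(G)$ of the support of $\theta_\rho$ does not meet the support of $\theta_\pi$, then $EP(\pi,\rho)=0$.*

Proof. Suppose first that $\dim V$ is odd. For a facet $s$, let $K_{s,n}$ be the Schneider–Stuhler subgroup of level $n$ ([SS] I.2). It is normal in the stabilizer $G_s$, and these groups shrink to $1$ as $n\to\infty$.

Let $\pi$ and $\rho$ be true representations for the moment. The theorem of Meyer and Solleveld ([MS] theorem 2.4) applies to any convex subcomplex $\Sigma$. It says that the chain complex of $\Sigma$ with coefficients $s\mapsto\pi^{K_{s,n}}$ is a resolution of $\pi_n=\sum_s\pi^{K_{s,n}}$, the sum being over the vertices of $\Sigma$.

Take $\Sigma$ as in lemma 5.1. The terms of the resolution are then finite sums of the projective $H$-modules $\mathrm{ind}_{H_s}^H(\pi^{K_{s,n}}\otimes\epsilon_s)$. Here $H_s=H\cap G_s$ is compact open in $H$, and $\epsilon_s$ is the orientation character.

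The $\pi_n$ increase to $\pi$. By 3.1(1), for large $n$ they contain the Bernstein components of $\pi|_H$ corresponding to the constituents of $\check\rho$. Then $\mathcal E_*(\pi,\rho)=H_*(H,\pi_n\otimes\rho)$, and so
$$(1)\qquad EP(\pi,\rho)=\sum_{s\in H\backslash\Sigma}\frac{(-1)^{\dim s}}{\mathrm{vol}(H_s)}\int_{H_s}\epsilon_s(h)\,\mathrm{tr}\big(h\,|\,\pi^{K_{s,n}}\big)\,\theta_\rho(h)\,dh.$$
By linearity, (1) holds for virtual representations when $n$ is large.

The trace in (1) is the mean of $\theta_\pi$ on $hK_{s,n}$. By hypothesis, there is a $G$-domain $\Omega$ such that $\theta_\pi=0$ on $\Omega$ and $\theta_\rho=0$ outside $\Omega$. The finitely many sets $H_s\cap\Omega$ are compact, so $(H_s\cap\Omega)K_{s,n}\subset\Omega$ for large $n$. All the integrands in (1) then vanish.

Suppose now that $\dim V$ is even. Embed $V$ in $V^+=W\oplus\mathbb H$ and put $G^+=SO(V^+)$. Let $\chi_n$ be a virtual representation of $F^\times$ whose character on $\mathfrak o_F^\times$ is $\mathbf 1_{1+\mathfrak p_F^n}$. Then $w(\chi_n)=1$, and 3.3(i) gives $EP(\pi,\rho)=EP(\chi_n\rtimes\rho,\pi)$.

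The support of $\theta_{\chi_n\rtimes\rho}$ lies in the image $B_n\subset\Gamma(G^+)$ of $(1+\mathfrak p_F^n)\times\mathrm{supp}\,\theta_\rho$. These compact sets decrease to the image of $\mathrm{supp}\,\theta_\rho$.

Suppose that semisimple elements $g\in G$ and $h\in H$ are conjugate in $G^+$. By Witt's theorem they are conjugate in $O(V)$. They are then conjugate in $G$, because the reflection in $v_0$ commutes with $h$. So $\bigcap B_n$ does not meet the image of $\mathrm{supp}\,\theta_\pi$. By compactness, neither does $B_n$ for large $n$. The odd case, applied to $(V^+,V)$, concludes the proof. $\square$

In particular, $EP(\pi,\rho)$ depends only on $\theta_\pi$ and $\theta_\rho$. By 2.3(ii), we may regard $EP$ as a bilinear form on $\mathcal Q(G)\times\mathcal Q(H)$.

## 6. The integral formula; application

### 6.1. The Euler characteristic formula

**Theorem.** *For all compatible $V,W$ and all $\pi,\rho$ of finite length, $EP(\pi,\rho)=I(\theta_\pi,\theta_\rho)$.*

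The proof occupies this paragraph and the next three. Put $\mathfrak d=EP-I$. By 3.3(i) and lemma 3.5, under the dimension condition of 3.3 we have
$$(1)\qquad\mathfrak d(\tau\rtimes\pi_0,\rho)=w(\tau)\,\mathfrak d(\pi_0,\rho).$$
We argue by induction on $d=\dim V>\dim W$. If $d\le2$, then $G$ is a torus, $H$ is trivial, and both sides equal $\dim\pi\cdot\dim\rho$.

Let $d\ge3$. By (1), we may replace $W$ by $W\oplus\mathbb H^r$ and $\rho$ by $(1\times\dots\times1)\rtimes\rho$. So we assume $r=0$. Then $\mathfrak d$ is a bilinear form on $\mathcal Q(G)\times\mathcal Q(H)$, and:

(2) $\mathfrak d(\theta,\theta')=0$ if $\theta$ vanishes near the support of $\theta'$;

(3) $\mathfrak d(\mathrm{Ind}_M^G\vartheta,\theta')=0$ if $M\ne G$ and $\vartheta\in\mathcal Q(M)$.

Assertion (2) is proposition 5.2 for $EP$, and is obvious for $I$. For (3), proposition 2.3(ii) shows that $\mathrm{Ind}_M^G\vartheta$ is a combination of characters of representations $\tau\rtimes\pi_0$. Apply (1) and the induction hypothesis.

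**Remark.** If one grants the supercuspidal case proved in [W1], then $\mathfrak d(\theta_f,\cdot)=0$ for all cusp forms $f$. The theorem then follows at once from (2), (3), proposition 2.3(i) and a partition of $\Gamma(H)$. The next three paragraphs make that reference unnecessary.

### 6.2. The trace of a cusp form

**Lemma.** *For any pair with $r=0$ and $A_G=1$, any cusp form $f$ on $G$ and any $\theta'\in\mathcal Q(H)$,*
$$EP(\theta_f,\theta')=\int_{H\backslash G}\int_Hf(g^{-1}hg)\theta'(h)\,dh\,dg,$$
*provided that $f$ is supported in $G_c$. The outer integrand has compact support.*

Proof. We may assume $\theta'=\theta_\rho$. An irreducible supercuspidal $\pi$ is projective, so $EP(\pi,\rho)=\dim\mathcal E_0(\pi,\rho)$. This is the multiplicity of $\check\pi$ in $\mathrm{ind}_H^G\rho$, and it is finite. Hence $f$ acts on $\mathrm{ind}_H^G\rho$ with finite rank. By 2.1(1), its trace is $EP(\theta_f,\theta_\rho)$.

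This operator has kernel $\int_Hf(g^{-1}hg')\rho(h)\,dh$. Its image consists of functions supported in a fixed compact subset of $H\backslash G$, so the kernel vanishes for $g$ outside that subset. Integrating the trace of the kernel over the diagonal gives the formula. $\square$

### 6.3. Descent at a point different from 1

**Lemma.** *If $1\notin\mathrm{supp}\,\theta'$, then $\mathfrak d(\theta,\theta')=0$ for all $\theta$.*

Proof. Fix $\theta$. By a partition of $\Gamma(H)$, it is enough to treat the $\theta'$ supported in a sufficiently small neighbourhood of a given $x\ne1$. Choose a small good neighbourhood $\omega\subset\mathfrak g_x$ such that $\omega\cap\mathfrak h_x$ is good for $H$. By 2.3(i), 6.1(2) and 6.1(3), we may assume $\theta=\theta_f$, with $f$ as in lemma 2.2. In particular $A_{G_x}=1$.

Let $V''$ and $W''$ be the kernels of $x-1$ in $V$ and $W$, with groups $G''$ and $H''$. Then $G_x=G'\times G''$ and $H_x=G'\times H''$, with the same factor $G'$. Moreover $\dim V''<d$.

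Let $\varphi$ be a cusp form on $G_x$ supported on compact elements, and let $\eta\in\mathcal Q(G_x)$ and $\vartheta\in\mathcal Q(H_x)$. Put
$$J_x(\varphi,\vartheta)=\int_{H_x\backslash G_x}\int_{H_x}\varphi(g^{-1}hg)\vartheta(h)\,dh\,dg,$$
$$I_x(\eta,\vartheta)=\sum_{T',T''}|W(G',T')|^{-1}|W(H'',T'')|^{-1}\int_{T'\times T''}c_\eta(y)c_\vartheta(y)D^{H_x}(y)\,dy.$$
Here $T'$ runs over the classes of anisotropic maximal tori of $G'$, and $T''$ over the set $\mathcal T$ of the pair $(V'',W'')$. We claim:

(1) $J_x(\varphi,\vartheta)=I_x(\theta_\varphi,\vartheta)$, and the outer integrand of $J_x$ has compact support.

Both sides are linear. The function $\varphi$ is a sum of tensor products of cusp forms supported on compact elements. By 2.3(ii), $\vartheta$ is also a sum of tensor products. For tensor products, both sides factor. The factors belonging to $(G'',H'')$ agree by lemma 6.2 and the induction hypothesis, and that lemma also gives the assertion on the support. The factors belonging to $G'$ agree by Weyl's integration formula. Indeed, the regular orbital integrals of a cusp form $\varphi'$ vanish off the elliptic set and equal $\theta_{\varphi'}$ on it.

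Put $\kappa=D^H(x)[Z_H(x):H_x]^{-1}$. We also claim:

(2) $I(\theta,\theta')=\kappa\,I_x(\theta_x,\theta'_x)$.

The elements which contribute to $I$ are conjugate to elements $xy$ with $y\in e^\omega\cap H_x$. Since $\omega$ is small, the fixed space of $xy$ is that of $y$ in $V''$. So, outside a set of measure zero, $xy$ contributes exactly when $y$ is conjugate to a general element of some $T'\times T''$. The torus attached to $xy$ is then that product. The class $\nu$ and the regular orbits are the same on both sides, and $D^H(xy)=D^H(x)D^{H_x}(y)$.

By 1.3(1), the $H$-classes of the $xy$ are the $Z_H(x)$-classes of the $y$. The group $Z_H(x)/H_x$ acts freely on the $H_x$-classes, because $Z_H(xy)$ is connected and hence contained in $H_x$. This proves (2).

Now apply 1.3(2), for $H$, to the inner integral of lemma 6.2. The function $g\mapsto\int_{H_x}f^g\theta'_x$ has compact support in $H_x\backslash G$, by (1) and the description of the $f^g$ in 2.2. So we may rearrange the integrals. Using (1), lemma 2.2(i) and (2), we obtain
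$$EP(\theta_f,\theta')=\kappa\int_{G_x\backslash G}J_x(f^g,\theta'_x)\,dg=\kappa\,I_x\big((\theta_f)_x,\theta'_x\big)=I(\theta_f,\theta').\qquad\square$$

### 6.4. The point 1

By lemma 6.3 and 6.1(2), $\mathfrak d(\theta,\theta')$ depends only on the germs of $\theta$ and $\theta'$ at $1$. We regard it as a bilinear form on germs. Fix a square $\lambda$ with $|\lambda|<1$. For a germ, or a function supported near $0$ in a Lie algebra, put $\gamma_\lambda(X)=\gamma(X/\lambda)$. We claim that
$$(1)\qquad\mathfrak d(\gamma_\lambda,\gamma'_\lambda)=|\lambda|^{\dim H}\,\mathfrak d(\gamma,\gamma').$$
We shall use the following elementary count:

(2) $SO_{n+1}\times SO_n$ has $n(n-1)/2=\dim SO_n$ positive roots.

By 1.3(4), it suffices to prove (1) for $\gamma=\gamma^G(Y/t)$, with $Y$ in a finite set and $t$ small. If $Y$ is not elliptic, $\gamma$ and $\gamma_\lambda$ are induced, and both sides vanish by 6.1(3).

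If $Y$ is elliptic, $\gamma$ is a multiple of the germ of $\theta_f$, where $f=f_t$ is given by lemma 2.2 with $x=1$. By (iii) of that lemma, the dilate of $f$ is the cusp form $f_{\lambda t}$, and its distribution is $(\theta_f)_\lambda$. Choose $\theta'$ with germ $\gamma'$ and small support. When $f$ and $\theta'$ are both dilated, the inner integral of lemma 6.2 is multiplied by $|\lambda|^{\dim H}$. Hence so is $EP$.

For $I$, write the variable of $T$ as $e^{\lambda X}$, and let $H''=SO(W'')$ be as in 3.4. Three factors appear:

- $|\lambda|^{\dim T}$, from the measure;
- $|\lambda|^{\dim H-\dim H''-\dim T}$, from $D^H$;
- $|\lambda|^{\dim H''}$, from the two coefficients, by 1.3(3) and (2).

Their product is again $|\lambda|^{\dim H}$. This proves (1).

By 1.3(3) and (1), $\mathfrak d$ vanishes on the pair $\hat\jmath(\mathcal O,\cdot),\hat\jmath(\mathcal O',\cdot)$ unless $\dim\mathcal O+\dim\mathcal O'=2\dim H$. By (2), this equality forces both orbits to be regular. If the odd space is not split, it has no regular orbit, and $\mathfrak d=0$.

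If the odd space is split, it has a single regular orbit. On its side, $\mathfrak d$ then factors through the coefficient of that orbit. This coefficient is $1$ for the principal series $\sigma=(1\times\dots\times1)\rtimes1$ of its group. It thus suffices to show that $\mathfrak d$ vanishes when one argument is $\sigma$.

If the odd space is $V$, this is 6.1(3). If it is $W$, write $W=\mathbb H^m\oplus W_1$ with $W_1$ a line. By 6.1(1), $\mathfrak d(\pi,\sigma)$ equals $\mathfrak d(\pi,1)$ for the pair $(V,W_1)$. For this pair, $U$ is a maximal unipotent subgroup, and $\xi$ is the generic character defined by a regular nilpotent element of $\mathfrak{so}(W_1^\perp)$. That element lies in $\mathcal O_\nu$. So, by 1.3(5),
$$\mathfrak d(\pi,1)=\dim\pi_{U,\xi}-c_{\theta_\pi,\mathcal O_\nu}(1)=0.$$
This completes the proof of theorem 6.1. $\square$

### 6.5. Proof of the main theorem

Let $\pi$ and $\rho$ be irreducible and tempered. Then $\check\rho$ is tempered, and theorems 4.2 and 6.1 give
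$$m(\rho,\pi)=\dim\mathcal E_0(\pi,\check\rho)=EP(\pi,\check\rho)=I(\theta_\pi,\theta_{\check\rho})=m_{geom}(\rho,\pi).\qquad\square$$

### 6.6. Consequence for tempered L-packets

Assume the properties of tempered $L$-packets listed in [W1] 13.2. Take a tempered packet for a quasi-split pair $(G,H)$, together with the corresponding packet for its other compatible inner form, if there is one. Then exactly one pair $(\rho,\pi)$ in their union satisfies $m(\rho,\pi)=1$. As observed in [W2], the deduction in [W1] §13 requires only the equality $m=m_{geom}$ for these pairs. It therefore applies unchanged.
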